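\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theor]{Definition}
\newtheorem{exa}[theor]{Example}
\newtheorem{rem}[theor]{Remark}

\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\td}{trdeg}
\def\sym{\mathfrak S}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\PP{\mathbb P}
\def\ab{{\rm ab}}
\def\tT{\widetilde T}
\def\tG{\widetilde G}
\def\bG{\mathbf G}
\def\bN{\mathbf N}

\title[Galois groups of general systems of equations]{Wreath enumerative problems with arbitrary deck groups and Galois groups of general systems of equations}
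\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Esterov and Lang found a homological criterion for the Galois group of an enumerative problem, pulled back along a covering, to be the full wreath product. It concerns a class of abelian coverings, and they applied it to systems of sparse polynomial equations. We give a criterion that holds for all coverings.

We then describe the Galois group of the general system $f_1=\ldots=f_n=0$ on an arbitrary $n$-dimensional variety in characteristic zero, where each $f_i$ runs over an arbitrary finite-dimensional space of functions. If the system has no proper square subsystem, the group is an explicit normal subgroup of a wreath product, with an abelian quotient given by resultants. In general, once the roots are lifted to all finite covers of the variety, the group is cut out by two kinds of identities: equalities between values of functions at two roots, and Poisson-type product formulas.
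\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Equations in one variable.}
Take linearly independent complex rational functions $\ell_0=1,\ell_1,\ldots,\ell_N$, where $N\geqslant1$, and consider the equation
\begin{equation}\label{eq:one}
c_0\ell_0(x)+\ldots+c_N\ell_N(x)=0 .
\end{equation}
Its \emph{Galois group} consists of the permutations of the roots produced by loops in the space of coefficients. By L\"uroth's theorem, $\ell_i=h_i\circ\varphi$, where $h=(h_0:\ldots:h_N)$ maps $\PP^1$ birationally onto a curve of some degree $d$. The roots form $d$ fibers of $\varphi$. So the Galois group lies in the wreath product $D\wr\sym_d$, where $D$ is the monodromy group of $\varphi$.

For monomials $\ell_i$, the group $D$ is cyclic and the inclusion is an equality \cite[Theorem 1.5]{EL}; this was first proved by Dvornicich and Zannier, see \cite[\S1.1]{EL26}. For other functions the answer involves the following map.

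\begin{defin}
We regard $D\wr\sym_d$ as the group of equivariant permutations of a free $D$-set with $d$ orbits. After choosing a point in every orbit, we can write its elements as $w=(a_1,\ldots,a_d;\pi)$ with $a_i\in D$ and $\pi\in\sym_d$. The \emph{index} $\ind w$ is the class of $a_1\cdots a_d$ in the abelianization $D^\ab$, which we write additively. The index is a homomorphism and does not depend on the chosen points.
\end{defin}

\begin{theor}\label{th:one}
Let $\mu_p\in D^\ab$ be the class of the local monodromy of $\varphi$ over $p\in\PP^1$, and let $\Lambda\subset D^\ab$ be generated by the sums of the $\mu_p$ over the fibers of $h$. The Galois group of \eqref{eq:one} equals $\ind^{-1}(\Lambda)$.
\end{theor}

\begin{exa}
1) If $h$ is injective, we get the full wreath product. We also get it for monomials, because $\{0\}$ is then a fiber of $h$, and $\mu_0$ generates $D$.

2) Consider $c_0+c_1\varphi^2+c_2(\varphi^3-\varphi)=0$ with $\varphi=8x^4-8x^2+1$. The group $D$ is dihedral of order $8$, the elements $\mu_{\pm1}$ form a basis of $D^\ab=(\Z/2\Z)^2$, and $\mu_\infty=\mu_1+\mu_{-1}$. Since $h(1)=h(-1)$, the Galois group has index $2$ in $D\wr\sym_3$.
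\end{exa}

\subsection{Structure of the paper.}
We prove three results.

(1) Theorem \ref{th:crit} removes all assumptions on the covering from the criterion of Esterov and Lang \cite[Theorem 1.19]{EL}. It is proved in Section \ref{sec:crit}.

(2) Theorem \ref{th:irr} computes the Galois group of a general system without proper square subsystems, on any variety and for any spaces of functions. It contains Theorem \ref{th:one} and the main result on sparse systems \cite[Theorem 3.14]{EL}. It is proved in Section \ref{sec:irr}.

(3) Theorem \ref{th:all}, our main result, drops the assumption on subsystems and holds over every field of characteristic zero. It is proved in Section \ref{sec:all}.

\subsection{Wreath enumerative problems.}
Following \cite{EL}, an \emph{enumerative problem} is an algebraic set $U\subset T\times C$ in a product of smooth connected complex varieties, such that $U\to C$ is a covering of finite degree $d$. Let $G\subset\sym_d$ be its monodromy group. A connected Galois covering $\phi:\tT\to T$ with deck group $D$ defines the \emph{wreath problem} $(\phi,{\rm id})^{-1}(U)$, whose monodromy group $\tG$ lies in $D\wr G$. There is no loss in taking $\phi$ connected and Galois: replacing a covering by its Galois closure does not change $\tG$.

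Fix $f\in C$ and a numbering $\delta$ of its solutions $x_1,\ldots,x_d\in T$. In the space of conditions with numbered solutions, let $V\subset T^d\times C$ be the component containing $(x_1,\ldots,x_d,f)$. The \emph{solution lattice} $H_\delta$ is the image of $H_1(V)$ in $H_1(T)^d$. Esterov and Lang prove that $\tG=D\wr G$ is equivalent to
\begin{equation}\label{eq:lattice}
H_1(T)^d=H_\delta+\phi_*H_1(\tT)^d ,
\end{equation}
provided that $\phi$ induces isomorphisms on the commutator subgroup of $\pi_1$ and on the torsion of $H_1$. This assumption forces $D$ to be abelian, and excludes, for instance, every non-trivial finite covering of a hyperbolic curve.

\begin{theor}\label{th:crit}
1) For any deck group $D$, we have $\tG=D\wr G$ if and only if \eqref{eq:lattice} holds and, for every set $S$ of one or two indices, the pull-back of the covering $\tT^S\to T^S$ to $V$ is connected.

2) If $D$ is nilpotent, then \eqref{eq:lattice} alone is sufficient. If $D$ is finite and not nilpotent, then it is not sufficient, for any degree $d$.
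\end{theor}

\subsection{General systems of equations.}
Let $X$ be an irreducible $n$-dimensional variety over a field $\Bbbk$ of characteristic zero, with function field $K$. Let $L_1,\ldots,L_n\subset K$ be non-zero finite-dimensional $\Bbbk$-subspaces; this is the setting of \cite{KK}. Dividing $L_i$ by one of its elements, we may assume that it has a basis $\ell_{i,0}=1,\ell_{i,1},\ldots$ These functions define a rational map $\ell_i$ from $X$ to a projective space $\PP_i$. The \emph{general system} is
\begin{equation}\label{eq:sys}
f_i:=\sum\nolimits_a c_{i,a}\ell_{i,a}=0,\qquad i=1,\ldots,n,
\end{equation}
with indeterminate coefficients $c_{i,a}$. Sparse systems are the case where $X$ is a torus and the $\ell_{i,a}$ are monomials.

Put $k=\Bbbk(c)$. We remove the poles of the $\ell_{i,a}$ from $X$. A dimension count then shows that every root of \eqref{eq:sys} is a generic point of $X$. Thus a \emph{root} is a $\Bbbk$-embedding $K\to\bar k$ satisfying \eqref{eq:sys}. The \emph{Galois group} $G$ is the image of $\Gal(\bar k/k)$ in the group of permutations of the finite set of roots. For $\Bbbk=\C$, it is the monodromy group \cite{H}.

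For $I\subset[n]:=\{1,\ldots,n\}$, let $K_I\subset K$ be the field generated over $\Bbbk$ by the $L_i$, $i\in I$. Let $c_I$ be the coefficients of the corresponding equations, and put $k_I=\Bbbk(c_I)$. Roots exist if and only if $\td K_I\geqslant|I|$ for all $I$. Necessity is again a dimension count. Conversely, Rado's theorem on independent transversals gives algebraically independent $t_i\in L_i$, and a generic system $t_i={\rm const}$ has a non-degenerate root. From now on we assume that roots exist.

\begin{defin}
A set $I$ is \emph{square} if $\td K_I=|I|$. The system is \emph{irreducible} if $\varnothing$ and $[n]$ are the only square sets.
\end{defin}

\subsection{Irreducible systems.}\label{ss:irr}
In this subsection $\Bbbk=\C$. Let $\PP=\PP_1\times\ldots\times\PP_n$, and let $\pi_J$ be its projection to the factors indexed by $J$. Let $C$ be the vector space of tuples $f=(f_1,\ldots,f_n)$, where $f_i$ is a linear form on $\PP_i$.

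\begin{defin}
A closed irreducible $n$-dimensional variety $Y\subset\PP$ is \emph{indecomposable} if $\dim\pi_J(Y)>|J|$ for all non-empty $J\subsetneq[n]$.
\end{defin}

The system \eqref{eq:sys} is irreducible exactly when the closure $Y$ of the image of $X$ in $\PP$ is indecomposable. It is then a wreath problem over the problem of solving $f=0$ on $Y$, and the deck group can be any finite group.

We shall need several such varieties at once. Let $Y_1,\ldots,Y_m\subset\PP$ be distinct and indecomposable, and let $d_j\geqslant1$ be the number of roots of a generic $f\in C$ on $Y_j$. Let $\tT_j\to T_j$ be a finite connected Galois covering of a smooth Zariski open subset of $Y_j$, with group $D_j$. The monodromy group $G$ of the roots of $f$ in $\bigsqcup\tT_j$ is contained in
$$W=\prod\nolimits_j W_j,\qquad W_j=D_j\wr\sym_{d_j},$$
and we have the homomorphism $\ind:W\to\bigoplus_j D_j^\ab$.

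Let $E$ be a prime divisor on the normalization of some $Y_j$. Denote by $\mu_E\in D_j^\ab$ the class of a small loop around $E$. It vanishes unless $E$ is one of the finitely many branch divisors. The \emph{resultant} $\Res_E$ is the push-forward to $C$ of the cycle $\{(y,f)\in E\times C\,|\,f(y)=0\}$. We write $\Res_E=\sum_R\nu_{E,R}R$, where $R$ runs over the irreducible hypersurfaces in $C$. At most one term is non-zero.

\begin{defin}
The \emph{resultant subgroup} $\Lambda\subset\bigoplus_jD_j^\ab$ is generated by the elements $\sum_E\nu_{E,R}\,\mu_E$, one for each $R$.
\end{defin}

\begin{theor}\label{th:irr}
1) We have $G=\ind^{-1}(\Lambda)$. In particular, $G$ is normal in $W$, and $W/G\simeq\big(\bigoplus_jD_j^\ab\big)/\Lambda$.

2) There is a finite set of prime divisors, depending only on $Y_1,\ldots,Y_m$, outside of which $\mu_E\in\Lambda$. Hence $W/G$ is a quotient of a finitely generated abelian group that does not depend on the coverings.
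\end{theor}

\begin{exa}
1) For $n=1$, the resultant of a point is the hyperplane of forms vanishing at its image. This gives Theorem \ref{th:one}.

2) Let $L_1=\ldots=L_n$, so that we permute the preimage of a generic linear section of a projective variety $Y$. Then $\Res_E$ is the Chow hypersurface of the image $E'\subset Y$ of $E$, with multiplicity $\deg(E\to E')$, and the Chow hypersurface determines $E'$ \cite[Chapter 3]{GKZ}. If $Y$ is normal, it follows that $W/G$ is the Galois group of the maximal abelian subcovering that is unramified in codimension $1$.

3) For an irreducible sparse system, only toric divisors contribute, and $\Lambda$ is generated by the vectors $\sum_{\gamma\in\mathcal G_B}d_\gamma\gamma$ of \cite[Theorem 3.14.1]{EL}. So the necessary condition given there is also sufficient.
\end{exa}

\begin{rem}
For trivial coverings, Theorem \ref{th:irr} contains the uniform position theorem, its extension to reducible curves by Entin \cite{En}, and Esterov's theorem on reduced irreducible sparse systems \cite{E}. Unramified cyclic coverings of curves appear in \cite{BF}. Bary-Soroker, Gorodetsky, Karidi and Sawin \cite{BGKS} obtain the full group $D\wr\sym_d$, with arbitrary $D$, for short intervals of univariate polynomials over finite fields; they too combine group theory with Kummer theory. The index was identified as an obstruction by Esterov and Lang, for tori in \cite{EL} and for algebraic groups in \cite{EL26}. Our resultants are the multigraded Chow forms of \cite{OT}.
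\end{rem}

\subsection{Arbitrary systems.}\label{ss:all}
We return to an arbitrary $\Bbbk$ and an arbitrary system \eqref{eq:sys}. The answer is simplest if we treat all finite covers of $X$ together. Let $M$ be an algebraic closure of $K$, and let $M_I$ be the algebraic closure of $K_I$ in $M$.

\begin{defin}
A \emph{framed root} is a $\Bbbk$-embedding $\omega:M\to\bar k$ satisfying \eqref{eq:sys}. We write $g(\omega)$ for the image of $g\in M$. Let $\Omega$ be the set of framed roots, and let $\bG$ be the image of $\Gal(\bar k/k)$ in the group of permutations of $\Omega$.
\end{defin}

The Galois group of the system on $X$, or on any finite cover of $X$, is the group induced by $\bG$ on the corresponding finite quotient of $\Omega$.

Choose a maximal chain of square sets $\varnothing=I_0\subsetneq\ldots\subsetneq I_r=[n]$, and put
$$B_s=I_s\setminus I_{s-1},\qquad M_s=M_{I_s},\qquad P_s=M_{s-1}\cdot K_{B_s}.$$
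Then $P_s$ is the function field of a variety $Z_s\subset\prod_{i\in B_s}\PP_i$ over $M_{s-1}$, and $M_s$ is the algebraic closure of $P_s$. Since the chain is maximal, $Z_s$ is indecomposable. Let $d_s$ be the number of roots on it of the equations $f_i=0$, $i\in B_s$. We write $\Omega_s$ and $\bG_s$ for $\Omega$ and $\bG$ of the subsystem $I_s$ on the field $K_{I_s}$.

\begin{defin}
1) A \emph{coincidence} is an equality $g(\omega)=g'(\omega')$ with $g,g'\in M$ and $\omega,\omega'\in\Omega$.

2) A \emph{cluster} of level $s$ is a set $\rho$ of $d_s$ framed roots that agree on $M_{s-1}$ and are pairwise distinct on $P_s$. We put $g(\rho)=\prod_{\omega\in\rho}g(\omega)$. For $Q\in M_{s-1}(c_{B_s})$, we define $Q(\rho)\in\bar k$ by applying any $\omega\in\rho$ to the coefficients of $Q$.

3) A \emph{Poisson relation} is an equality of finite products
\begin{equation}\label{eq:poisson}
\prod\nolimits_t g_t(\rho_t)=\prod\nolimits_t Q_t(\rho_t),
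\end{equation}
where the $\rho_t$ are clusters of one level $s$, every $g_t\in M_s^*$ has a positive power in $P_s$, and $Q_t\in M_{s-1}(c_{B_s})$.
\end{defin}

Both kinds of identities are listed explicitly in Lemmas \ref{l:coinc} and \ref{l:poisson}: coincidences come from square subsystems, and Poisson relations from linear dependencies between resultants modulo an integer. A permutation of $\Omega$ \emph{preserves} them if each of them holds for given framed roots exactly when it holds for their images.

To describe the structure of $\bG$, fix $s$ and put $\F=\bar k_{I_{s-1}}$. Every $\eta\in\Omega_{s-1}$ gives a subfield $F_\eta=\eta(M_{s-1})\subset\F$ and turns $Z_s$ into a variety $Z_\eta$ over $\F$. Only finitely many fields and varieties arise. Let $Y_1,\ldots,Y_m$ be the distinct varieties $Z_\eta$, and put $\mathcal F_j=\{F_\eta\,|\,Z_\eta=Y_j\}$. Define
$$D_j\ \subset\prod_{F\in\mathcal F_j}\Gal\big(\overline{F(Y_j)}\,/\,F(Y_j)\big)$$
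as the group of tuples of automorphisms that agree on the pairwise intersections of their domains in $\overline{\F(Y_j)}$. We shall see that $D_j$ is the Galois group of an extension of $\F(Y_j)$. So the resultant subgroup $\Lambda\subset\bigoplus D_j^\ab$ is defined, as a closed subgroup (see Subsection \ref{ss:kummer}).

\begin{theor}\label{th:all}
For every $\Bbbk$, $X$ and $L_1,\ldots,L_n$ as above, the following hold.

1) The group $\bG$ consists of all permutations of $\Omega$ that preserve coincidences and Poisson relations.

2) We have $\bG_0=\Gal(\bar\Bbbk/\Bbbk)$ and $\bG_s=\bN_s\rtimes\bG_{s-1}$, where
$$\bN_s=\ind^{-1}(\Lambda)\subset\prod\nolimits_jD_j\wr\sym_{d_s}.$$
\end{theor}

When the square subsystems have irreducible fibers, no framing is needed.

\begin{cor}\label{c:reduced}
Assume that $K_I$ is algebraically closed in $K$ for every square $I$. Then $G$ consists of all permutations of the roots that preserve the $n$ equivalence relations $\ell_i(x)=\ell_i(x')$.
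\end{cor}

In general, we have two further descriptions, which involve only finite groups.

\begin{prop}\label{p:finite}
Let $\Bbbk=\C$.

1) After $X$ is replaced by a suitable finite cover, $G$ is an iterated semidirect product of $r$ finite groups. The $s$-th one is given by Theorem \ref{th:irr} for finite coverings of the varieties $Y_j$ of level $s$.

2) On $X$ itself, $G=N_1\cdots N_n$ is the product of the normal subgroups $N_i$ obtained by varying only the $i$-th equation of a generic system. The group $N_i$ is given by Theorem \ref{th:irr} with $n=1$, applied to the map $\ell_i$ on the curve defined by the other equations.
\end{prop}

\begin{exa}
Let $u=\varphi(x)$ be a rational function with monodromy group $D$, and consider the system
$$a_0+a_1y+\ldots+a_my^m=0,\qquad c_0+c_1yu+c_2u^2=0 .$$
Its Galois group $G$ lies in $(D\wr\sym_2)\wr\sym_m$ and maps onto $\sym_m$. Let $e$ be the largest integer such that $u^{1/e}$ lies in the Galois closure of $\C(x)/\C(u)$. The roots $y_j$ give $m$ conics $Y_j=\{(1:y_ju:u^2)\}$, which meet exactly at $u=0$ and $u=\infty$. Hence $\Lambda$ is the preimage of the diagonal under $(D^\ab)^m\to(\Z/e\Z)^m$. The product of the two roots $u$ on $Y_j$ does not depend on $j$. Its $e$-th root gives Poisson relations, which impose the same diagonal condition on all of $G$. So $G$ has index $e^{m-1}$ in the iterated wreath product.
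\end{exa}

\begin{rem}
1) Reducible sparse systems were left open in \cite{EL}, and were treated for two variables in \cite{EL26}.

2) Characteristic zero is essential. In characteristic $p\geqslant5$, the roots of $c_0+c_1x+c_2x^p$ form an affine line over $\F_p$, so already Theorem \ref{th:one} fails.
\end{rem}

\section{Subgroups of wreath products and the proof of Theorem \ref{th:crit}}\label{sec:crit}

\subsection{Two lemmas on groups.}
The commutator argument in the first lemma is standard in the theory of subdirect products, see \cite{BM}.

\begin{lemma}\label{l:pairs}
Let $H\subset D^d$ be a subgroup that maps onto $(D^\ab)^d$. Assume that $D$ is nilpotent, or that $H$ maps onto $D^S$ whenever $|S|\leqslant2$. Then $H=D^d$.
\end{lemma}
\begin{proof}
A subgroup of a nilpotent group that maps onto the abelianization is the whole group. This settles the first case. In the second case we may assume $d\geqslant3$. Given $a_2,\ldots,a_d\in D$, choose $h_i\in H$ with first coordinate $a_i$ and $i$-th coordinate $1$. The commutator $[\ldots[h_2,h_3],\ldots,h_d]$ has first coordinate $[\ldots[a_2,a_3],\ldots,a_d]$, and its other coordinates are $1$. The same works for every coordinate. So $H$ contains $(\gamma_{d-1}D)^d$, where $\gamma_\bullet$ is the lower central series. Passing to the quotient, we return to the first case.
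\end{proof}

For points $x,y$ in different orbits of a free $D$-set, let $\tau_{x,y}$ be the equivariant permutation that exchanges $x$ and $y$ and fixes the points of the other orbits. We have $w\tau_{x,y}w^{-1}=\tau_{wx,wy}$ for all $w\in D\wr\sym_d$.

\begin{lemma}\label{l:transp}
For $d\geqslant2$, the elements $\tau_{x,y}$ generate the kernel of $\ind:D\wr\sym_d\to D^\ab$.
\end{lemma}
\begin{proof}
They lie in the kernel. The group they generate contains $\sym_d$ and the elements with entries $(a,a^{-1})$ in any two positions and $1$ elsewhere. Since
$$(a,a^{-1})\,(b,b^{-1})\,\big((ab)^{-1},ab\big)=(1,a^{-1}b^{-1}ab),$$
it contains $[D,D]^d$. Modulo this subgroup, it contains all vectors with zero sum.
\end{proof}

\subsection{Proof of Theorem \ref{th:crit}.}
The group $\tG$ maps onto $G$, and the kernel $H\subset D^d$ is the image of $\pi_1(V)$. Thus $\tG=D\wr G$ means $H=D^d$. We have $H_1(T)/\phi_*H_1(\tT)=D^\ab$, so \eqref{eq:lattice} means that $H$ maps onto $(D^\ab)^d$. The pull-back of $\tT^S\to T^S$ is connected if and only if $H$ maps onto $D^S$. Part 1 and the nilpotent case now follow from Lemma \ref{l:pairs}.

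A finite non-nilpotent group $D$ has a maximal subgroup $D'$ that is not normal. Then $D'$ does not contain $[D,D]$, so it maps onto $D^\ab$. Take a connected $D$-covering $\tT$ of a punctured line $T$. Let $C$ be the space of $d$-tuples of points of $\tT/D'$ with distinct images in $T$, and let these images be the solutions. Then $H=(D')^d\ne D^d$, although \eqref{eq:lattice} holds. \hfill$\square$

\section{Irreducible systems and the proof of Theorem \ref{th:irr}}\label{sec:irr}

We use the notation of Subsection \ref{ss:irr}. Shrinking the $T_j$ does not change $G$. So we may assume that they are disjoint, and that all non-empty fibers of $\pi_J$ on $T_j$ have dimension $n-\dim\pi_J(Y_j)$. Put $T=\bigsqcup T_j$. By indecomposability,
\begin{equation}\label{eq:fibers}
\dim\{y'\in T\,|\,\pi_J(y')=\pi_J(y)\}\leqslant n-|J|-1\qquad\text{for } y\in T,\ \ \varnothing\ne J\subsetneq[n].
\end{equation}
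We first show that $G$ contains the kernel of the index, by an equivariant version of the classical method of double transitivity and transpositions \cite{H}.

\subsection{Pairs of roots.}
For $S\subset[n]$, let $C_S$ be the space of tuples $(f_i)_{i\in S}$. Let $\mathcal U_S\subset\tT_j\times\tT_l\times C_S$ be the set of triples $(x,x',f)$ such that $x$ and $x'$ have distinct images in $\PP$ and $f(x)=f(x')=0$.

\begin{lemma}\label{l:inc}
The variety $\mathcal U_S$ is irreducible of dimension $\dim C_S+2n-2|S|$, and it dominates $\tT_j\times\tT_l$.
\end{lemma}
\begin{proof}
It is locally given by $2|S|$ equations, so every component has at least the stated dimension. Stratify it by the set $J$ of all $i\in S$ with $\pi_i(x)=\pi_i(x')$. Note that $J\ne[n]$. On each stratum, the pair $(x,x')$ imposes exactly $2|S|-|J|$ independent linear conditions on $f$. The stratum $J=\varnothing$ is a vector bundle over a dense open subset of $\tT_j\times\tT_l$, and has the stated dimension. By \eqref{eq:fibers}, the other strata have smaller dimension.
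\end{proof}

For $S=[n]$ we draw two conclusions.

(a) The group $G$ is transitive on ordered pairs of roots in $\tT_j$ with distinct images in $T_j$.

(b) For generic $f\in C$, distinct roots in $T$ have distinct images in $\PP_1$.

\begin{lemma}\label{l:curves}
Fix generic $f_2,\ldots,f_n$. There are distinct irreducible curves $\Gamma_j\subset\PP_1$ of degrees $d_j$, and a finite set $\Sigma$ containing the singular points of their union, with the following property. Outside finitely many points, $\pi_1$ makes the curve $\{f_2=\ldots=f_n=0\}\subset\tT_j$ a connected $D_j$-covering of $\Gamma_j\setminus\Sigma$.
\end{lemma}
\begin{proof}
Take $S=\{2,\ldots,n\}$ and $l=j$. Over a dense Zariski open subset of $C_S$, the curves in question are smooth and form a topologically locally trivial family. Over this subset, the condition that $x$ and $x'$ lie on the same component of the curve is open and closed in $\mathcal U_S$. By Lemma \ref{l:inc}, the generic curve is connected.

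Its image in $T_j$ is therefore irreducible. It is not contracted by $\pi_1$, because $d_j\geqslant1$. By (b), $\pi_1$ is generically injective on the union of these $m$ curves. Let $\Gamma_j$ be the closures of their images.
\end{proof}

\subsection{The kernel of the index.}
Let $W_j^0\subset W_j$ be the kernel of the index, regarded as a subgroup of $W$.

\begin{prop}\label{p:kernel}
The group $G$ contains every $W_j^0$.
\end{prop}
\begin{proof}
We fix generic $f_2,\ldots,f_n$ and move the hyperplane $f_1=0$ in $\PP_1$.

I. Let $d_j\geqslant2$. The dual variety of $\Gamma_j$ is an irreducible hypersurface whose own dual is $\Gamma_j$, and a generic tangent hyperplane touches $\Gamma_j$ at a single point, with multiplicity $2$; see \cite[Chapter 1]{GKZ} or \cite[\S2]{En}. By biduality, this hypersurface is not a hyperplane, and is not contained in the dual variety of another $\Gamma_l$. So a generic tangent hyperplane avoids $\Sigma$ and is transversal to the other curves.

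Along a small loop around the dual hypersurface at such a point, two roots are exchanged inside a small disc in $\Gamma_j\setminus\Sigma$. Each of the remaining roots stays in a disc of its own. The coverings are trivial over the discs, so the loop induces some $\tau_{x,y}\in W_j$ and acts trivially on the other $\tT_l$. By (a), $G$ contains all $\tau_{x,y}\in W_j$. By Lemma \ref{l:transp}, it contains $W_j^0$.

II. Let $d_j=1$, so that $\Gamma_j$ is a line and $W_j^0=[W_j,W_j]$. (A similar use of commutators for hyperplane arrangements appears in \cite{CFR}.) Take a generic pencil of hyperplanes, and identify it with $\Gamma_j$ by means of the point of intersection. The roots form a covering of this line with finitely many punctures, among which we include $\Sigma\cap\Gamma_j$. Choose a standard generating system of loops around the punctures, and let $w_p\in G$ be the monodromy around $p\in\Sigma\cap\Gamma_j$. The $j$-th components of these elements generate $W_j$, because the covering of $\Gamma_j\setminus\Sigma$ is connected.

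The member of the pencil at $p$ is a generic hyperplane through $p$. If $p\notin\Gamma_l$, it is transversal to $\Gamma_l$ and avoids $\Sigma\cap\Gamma_l$, so the $l$-th component of $w_p$ is trivial. No line other than $\Gamma_j$ contains two distinct points $p,q\in\Gamma_j$. Hence the $l$-th component of $[w_p,w_q]$ is trivial if $l\ne j$ and $d_l=1$. If $d_l\geqslant2$, this component lies in $W_l^0$, which is contained in $G$ by step I. Thus $G\cap W_j$ contains the pairwise commutators of a set of generators of $W_j$. It is normal in $W_j$, because $G$ projects onto $W_j$. Therefore it contains $[W_j,W_j]$.
\end{proof}

\subsection{The image of the index.}\label{ss:kummer}
Proposition \ref{p:kernel} holds over any algebraically closed field $\F$ of characteristic zero. Indeed, all the data are defined over a countable algebraically closed subfield, which embeds in $\C$, and extending an algebraically closed ground field does not change the Galois group. We work over $\F$ in this subsection.

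Let $\mathcal K_j$ be a Galois extension of $\F(Y_j)$ with group $D_j$. We allow it to be infinite; then $D_j$, $D_j^\ab$ and $W$ are profinite. Every root $z$ of the general system on $Y_j$ is a generic point of $Y_j$. So $\mathcal K_j$ defines an extension $\mathcal K_z$ of $\F(z)$ inside $\overline{\F(c)}$. An element $w\in W$ is the same thing as a permutation $z\mapsto z'$ of the roots on each $Y_j$, together with $\F$-isomorphisms $w_z:\mathcal K_z\to\mathcal K_{z'}$ sending $z$ to $z'$.

A \emph{family of radicals} consists of an integer $e\geqslant1$, functions $h_j\in\F(Y_j)^*$, and elements $y_z\in\mathcal K_z$ such that $y_z^e=h_j(z)$ for all $j$ and all roots $z\in Y_j$.

\begin{lemma}\label{l:kummer}
An element $w\in W$ is induced by an automorphism of $\overline{\F(c)}$ over $\F(c)$ if and only if $\prod_zw_z(y_z)=\prod_zy_z$ for every family of radicals with $\prod_zy_z\in\F(c)$.
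\end{lemma}
\begin{proof}
By compactness, we may assume that the $D_j$ are finite. The radicals $\sqrt[e]{h_j}$ define a character $\chi$ of $\bigoplus D_j^\ab$, and by Kummer theory every character arises in this way. By the definition of the index,
$$\prod\nolimits_zw_z(y_z)=\chi(\ind w)\prod\nolimits_zy_z .$$
In particular, $\chi$ is trivial on $\ind G$ exactly when $\prod y_z\in\F(c)$. So the condition of the lemma says that $\ind w\in\ind G$. By Proposition \ref{p:kernel}, this is equivalent to $w\in G$.
\end{proof}

For $h\in\F(Y_j)^*$, let $\Nm h\in\F(c)$ be the product of its values at the roots on $Y_j$. The pairs $(y,f)$ with $y$ in the normalization of $Y_j$ and $f(y)=0$ form a vector bundle over the normalization. Its projection to $C$ is proper and generically finite. Under such a map, the push-forward of the divisor of a function is the divisor of its norm \cite[Proposition 1.4]{F}. This gives the Poisson formula
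\begin{equation}\label{eq:norm}
\dv\Nm h=\sum\nolimits_E\ord_E(h)\Res_E .
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:irr}.1]
Let $\chi$ be the character of a family of radicals. For a divisor $E$ over $Y_j$, write $\ord_Eh$ for $\ord_Eh_j$. Then $\chi(\mu_E)=\zeta_e^{\ord_Eh}$ with $\zeta_e=\exp(2\pi i/e)$. Over $\F$, we take this formula as the definition of $\mu_E$, for a fixed compatible system of primitive roots of unity $\zeta_e$.

The character $\chi$ is trivial on $\ind G$ if and only if $\prod_j\Nm h_j=(\prod y_z)^e$ is an $e$-th power in $\F(c)$. By \eqref{eq:norm} and unique factorization, this means that $e$ divides $\sum_E\nu_{E,R}\ord_Eh$ for every $R$, that is, $\chi$ is trivial on $\Lambda$. Hence $\ind G=\Lambda$, and Proposition \ref{p:kernel} gives $G=\ind^{-1}(\Lambda)$.
\end{proof}

Passing to the limit, we get the same equality for infinite $\mathcal K_j$, with $\Lambda$ the closed subgroup generated by the elements $\sum_E\nu_{E,R}\mu_E$. These sums are finite, because the preimage of $R$ in the above vector bundle has finitely many components.

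\begin{proof}[Proof of Theorem \ref{th:irr}.2]
Choose a smooth $T$ satisfying \eqref{eq:fibers}, without reference to the coverings. Let $E$ and $E'$ be prime divisors meeting $T$, possibly equal. Consider the triples $(y,y',f)$, where $y\in E\cap T$ and $y'\in E'\cap T$ are distinct roots of $f$. Those with $\{i\,|\,\pi_i(y)=\pi_i(y')\}=J$ form a set of dimension at most
$$(n-1)+(n-|J|-1)+\dim C-(2n-|J|)=\dim C-2 .$$
The pairs $(y,f)$ form a variety of dimension $\dim C-1$. Therefore $\Res_E$ is an irreducible hypersurface of multiplicity $1$, and $\Res_E\ne\Res_{E'}$ for $E\ne E'$.

Only finitely many prime divisors miss $T$. So, with finitely many exceptions, $\mu_E$ is itself one of the generators of $\Lambda$. If $T^\circ$ is the complement in $T$ of the exceptions, then $W/G$ is a quotient of $H_1(T^\circ)$.
\end{proof}

\section{Arbitrary systems and the proof of Theorem \ref{th:all}}\label{sec:all}

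We use the notation of Subsection \ref{ss:all}. The new difficulty is that different roots of a subsystem may lead to the same variety $Y_j$, but to coverings of it defined over different fields $F_\eta$. These fields need not be algebraically independent. In Subsection \ref{ss:glue}, we show that the coverings nevertheless interact only in pairs.

\subsection{Coincidences and Poisson relations.}\label{ss:rel}

\begin{lemma}\label{l:coinc}
Let $I$ be the set of all $i$ such that the framed roots $\omega$ and $\omega'$ agree on $L_i$. Then $I$ is square, and $\omega(M)\cap\omega'(M)=\omega(M_I)=\omega'(M_I)$.
\end{lemma}
\begin{proof}
The intersection contains $\omega(M_I)=\omega'(M_I)$. So its transcendence degree $t$ satisfies $t\geqslant\td K_I\geqslant|I|$. The compositum $\omega(M)\omega'(M)$ has transcendence degree at most $2n-t$. Over it, the indeterminates $c$ satisfy $2n-|I|$ independent linear equations, so this degree is at least $2n-|I|$. Hence $t=\td K_I=|I|$, and both statements follow.
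\end{proof}

Now fix $s$, and put $I=I_{s-1}$, $B=B_s$, $\F=\bar k_I$. For a framed root $\omega$, the indeterminates $c_I$ satisfy $|I|$ independent linear equations over the field $\omega(M_I)$, which has transcendence degree $|I|$. Hence $\omega(M_I)\subset\F$, and $\omega$ restricts to some $\eta\in\Omega_{s-1}$. As $c_B$ is algebraically independent over $\F$, the values $Q(\rho)$ are well defined. There are finitely many $F_\eta$ and $Z_\eta$, because $Z_s$ is defined over a finite extension of $K_I$.

Conversely, let $\eta\in\Omega_{s-1}$. Its extensions to $P_s$ that satisfy the equations $f_i=0$, $i\in B$, correspond to the $d_s$ roots $z$ of these equations on $Z_\eta$. Each of them extends to $M_s$, with image $\overline{F_\eta(z)}$. Thus $\Omega_s\to\Omega_{s-1}$ is onto, and a cluster over $\eta$ consists of one framed root for every $z$.

\begin{lemma}\label{l:poisson}
Let $\rho_t$ be clusters of level $s$ over $\eta_t\in\Omega_{s-1}$, and let $g_t^e=h_t\in P_s^*$. Put $\Pi=\prod_tg_t(\rho_t)$. The following are equivalent:

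(i) $\Pi$ is the left hand side of a Poisson relation \eqref{eq:poisson};

(ii) $\Pi\in\F(c_B)$;

(iii) the divisor $\sum_t\sum_E\ord_E(h_t)\,\eta_t(\Res_E)$ is divisible by $e$, where $E$ runs over the prime divisors of the normalization of $Z_s$.
\end{lemma}
\begin{proof}
We have $\Pi^e=\prod_t\eta_t(\Nm h_t)$. So (ii) and (iii) are equivalent by \eqref{eq:norm}, and (i) clearly implies (ii).

Assume (ii), and fix a monomial order. Write $\eta_t(\Nm h_t)$ as a constant $\lambda_t\in F_{\eta_t}$ times a product of integer powers of monic irreducible polynomials over $F_{\eta_t}$. These polynomials remain irreducible over $\F$, because $F_{\eta_t}$ is algebraically closed. So $\Pi$ is a product of integer powers of the same polynomials and of suitable $e$-th roots of the $\lambda_t$. Each factor lies in one of the fields $F_{\eta_t}(c_B)$. Grouping the factors accordingly gives (i).
\end{proof}

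\subsection{Gluing automorphisms.}\label{ss:glue}
In this subsection, $F_1,\ldots,F_q$ are arbitrary algebraically closed subfields of an algebraically closed field $\F$ of characteristic zero. We use two standard facts in characteristic zero \cite[XIII, 4.6 and 2.12]{SGA}.

(F1) The \'etale fundamental group of a smooth connected variety does not change under extension of the algebraically closed ground field.

(F2) For finite $S\subset\F$, the \'etale fundamental group of $\mathbb A^1_\F\setminus S$ is the free profinite group on elements $x_p$, $p\in S$, where $x_p$ generates an inertia group over $p$.

For independent systems of fields, the next lemma is a known amalgamation property of algebraically closed fields, cf.\ \cite{CH}. We need it without independence.

\begin{lemma}\label{l:glue}
Let $u=(u_1,\ldots,u_b)$ be indeterminates, and let $A_j$ be the algebraic closure of $F_j(u)$ in $\overline{\F(u)}$. If automorphisms $\alpha_j\in\Gal(A_j/F_j(u))$ agree on the intersections $A_i\cap A_j$, then they have a common extension in $\Gal(\overline{\F(u)}/\F(u))$.
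\end{lemma}
\begin{proof}
Let first $b=1$. Fix a finite $S\subset\F$, and let $\Phi$ be the group in (F2). For an algebraically closed $F\subset\F$, let $A_F^S$ be the maximal algebraic extension of $F(u)$ unramified outside $(S\cap F)\cup\{\infty\}$. Let $\theta_F$ be the endomorphism of $\Phi$ that fixes $x_p$ for $p\in F$ and kills the other generators. By (F1), the restriction $\Phi\to\Gal(A_F^S/F(u))$ is onto and has the same kernel as $\theta_F$. So we can identify this Galois group with $\theta_F(\Phi)$. Note that $\theta_F\theta_{F'}=\theta_{F\cap F'}$.

Put $\theta_j=\theta_{F_j}$. The restriction of $\alpha_j$ to $A^S_{F_j}$ is an element $t_j\in\theta_j(\Phi)$, and the assumption gives $\theta_i(t_j)=\theta_j(t_i)$. Suppose that $t\in\Phi$ satisfies $\theta_i(t)=t_i$ for all $i<j$. Then $t'=t\,\theta_j(t)^{-1}t_j$ satisfies $\theta_j(t')=t_j$, and for $i<j$,
$$\theta_i(t')=t_i\,\theta_j(t_i)^{-1}\,\theta_i(t_j)=t_i .$$
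By induction, some element of $\Phi$ restricts to all the $t_j$. Hence the elements of $\Gal(\overline{\F(u)}/\F(u))$ that agree with $\alpha_j$ on $A^S_{F_j}$ for all $j$ form a non-empty closed set. These sets decrease as $S$ grows, and $A_j=\bigcup_SA^S_{F_j}$. Compactness gives the common extension.

For $b>1$, put $u'=(u_1,\ldots,u_{b-1})$ and $F_j'=\overline{F_j(u')}$. By induction, the restrictions of the $\alpha_j$ to the $F_j'$ have a common extension to $\overline{\F(u')}$ over $\F(u')$. Extend it to an automorphism $\alpha$ of $\overline{\F(u)}$ fixing $u_b$. The automorphisms $\alpha^{-1}\alpha_j$ of $A_j$ fix $F_j'(u_b)$ and agree on the intersections. The case $b=1$, for the subfields $F_j'\subset\overline{\F(u')}$, finishes the proof.
\end{proof}

\begin{lemma}\label{l:radical}
Let $Y$ be an irreducible variety over $F_0=\bigcap F_j$. Assume that $h\in\F(Y)^*$ has an $e$-th root in the compositum $\F\cdot\overline{F_1(Y)}\cdots\overline{F_q(Y)}$. Then $h=a^eh_1\cdots h_q$ with $a\in\F(Y)$ and $h_j\in F_j(Y)$.
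\end{lemma}
\begin{proof}
We may assume that $Y$ is smooth and projective. A finite extension of $F_j(Y)$ is ramified only along divisors defined over $F_j$. So every prime divisor $E$ of $Y_\F$ with $e\nmid\ord_Eh$ is defined over some $F_j$.

The group ${\rm Pic}^0(Y_{F_j})$ is divisible, and the N\'eron--Severi groups of $Y$ over $F_0$ and over $F_j$ coincide. Hence $E\equiv E_0+\dv h_E$ modulo $e$, for a divisor $E_0$ defined over $F_0$ and some $h_E\in F_j(Y)^*$. Dividing $h$ by the functions $h_E^{\ord_Eh}$, we may assume that $\dv h$ is congruent modulo $e$ to a divisor defined over $F_0$. Then $\sqrt[e]h$ defines an \'etale cyclic covering of the complement of this divisor. By (F1), the covering is defined over $F_0$. So $h$ is a function in $F_0(Y)$ times an $e$-th power.
\end{proof}

\subsection{Proof of Theorem \ref{th:all}.1.}
Automorphisms of $\bar k$ over $k$ clearly preserve both kinds of identities. Conversely, let $\sigma$ be a permutation of $\Omega$ preserving them. It defines isomorphisms
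$$\alpha_\omega=(\sigma\omega)\circ\omega^{-1}:\ \omega(M)\to(\sigma\omega)(M).$$
Since $\sigma$ preserves coincidences, any two of them agree on the intersection of their domains. We must extend all of them to one element of $\Gal(\bar k/k)$. We argue by induction on $r$. If $r=0$, then every domain equals $\bar k=\bar\Bbbk$, and there is nothing to prove. Let $r>0$, and use the notation of Subsection \ref{ss:rel} with $s=r$.

\smallskip
{\it I: reduction to the last step.}
As $\sigma$ preserves coincidences, it induces a permutation of $\Omega_{r-1}$. This permutation preserves the coincidences and the Poisson relations of the subsystem $I$. By induction, it comes from an element of $\Gal(\F/k_I)$, which extends to an element of $\Gal(\bar k/k)$. Composing $\sigma$ with the inverse of the latter, we may assume that $\sigma$ acts trivially on $\Omega_{r-1}$.

\smallskip
{\it II: an element of the wreath product.}
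Every $\omega$ gives $\eta\in\Omega_{r-1}$ and a root $z$ on $Z_\eta=Y_j$, whose coordinates are the values $\ell_{i,a}(\omega)$, $i\in B$. The root $z'\in Y_j$ given by $\sigma\omega$ depends only on $z$, and $z\mapsto z'$ is a permutation, because $\sigma$ preserves coincidences.

Fix a root $z\in Y_j$. The maps $\alpha_\omega$ for the framed roots over $z$ give, for each $F\in\mathcal F_j$, one $F$-isomorphism $\overline{F(z)}\to\overline{F(z')}$ sending $z$ to $z'$. Compose them with a fixed $\F$-isomorphism $\overline{\F(z')}\to\overline{\F(z)}$ sending $z'$ to $z$. Among the coordinates of $z$, choose a transcendence basis $u$ of $\F(z)$ over $\F$. Then $\overline{F(z)}=\overline{F(u)}$ for all $F\in\mathcal F_j$, so Lemma \ref{l:glue} applies. We conclude that these $\alpha_\omega$ extend to one $\F$-isomorphism
$$w_z:\mathcal K_z\to\mathcal K_{z'},\qquad \mathcal K_z=\F\cdot\prod\nolimits_{F\in\mathcal F_j}\overline{F(z)} .$$
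The fields $\mathcal K_z$ come from the Galois extension $\mathcal K_j=\F\cdot\prod_F\overline{F(Y_j)}$ of $\F(Y_j)$. By Lemma \ref{l:glue} again, its Galois group is the group $D_j$ of Subsection \ref{ss:all}. The $w_z$ thus form an element $w\in\prod_jD_j\wr\sym_{d_r}$.

\smallskip
{\it III: checking the condition of Lemma \ref{l:kummer}.}
Take a family of radicals $y_z^e=h_j(z)$ with $\prod y_z\in\F(c_B)$. The embedded variety $Y_j$ has a smallest field of definition, so it is defined over the intersection of the fields in $\mathcal F_j$. By Lemma \ref{l:radical}, we can write $h_j=a_j^e\prod_{F\in\mathcal F_j}h_{j,F}$ with $h_{j,F}\in F(Y_j)$.

For every pair $t=(j,F)$, choose $\eta_t$ with $Z_{\eta_t}=Y_j$ and $F_{\eta_t}=F$. Choose a cluster $\rho_t=\{\omega_{t,z}\}$ over $\eta_t$, indexed by the roots $z\in Y_j$. Let $g_t\in M$ be an $e$-th root of the function in $P_r$ that $\eta_t$ takes to $h_{j,F}$. Then, for some roots of unity $\zeta_z$,
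$$y_z=\zeta_z\,a_j(z)\prod_{t=(j,F)}g_t(\omega_{t,z}),\qquad
w_z(y_z)=\zeta_z\,a_j(z')\prod_{t=(j,F)}g_t(\sigma\omega_{t,z}),$$
where the products run over $F\in\mathcal F_j$. Multiply over all $j$ and $z$, and put $a=\prod\zeta_z\prod\Nm a_j\in\F(c_B)^*$. We get
$$\prod\nolimits_zy_z=a\prod\nolimits_tg_t(\rho_t),\qquad\prod\nolimits_zw_z(y_z)=a\prod\nolimits_tg_t(\sigma\rho_t).$$
The first equality shows that $\prod g_t(\rho_t)\in\F(c_B)$. By Lemma \ref{l:poisson}, this product is the left hand side of a Poisson relation. The permutation $\sigma$ preserves the relation. It does not change the right hand side, since it acts trivially on $\Omega_{r-1}$. Hence $\prod g_t(\sigma\rho_t)=\prod g_t(\rho_t)$, and so $\prod w_z(y_z)=\prod y_z$.

By Lemma \ref{l:kummer}, some automorphism of $\bar k$ over $\F(c_B)$ extends all the $w_z$, and therefore all the $\alpha_\omega$. \hfill$\square$

\subsection{Proof of Theorem \ref{th:all}.2.}\label{ss:split}
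The statement on $\bG_0$ is clear, and it is enough to treat $s=r$. Let $\bN_r$ be the image in $\bG$ of the normal subgroup $\Gal(\bar k/\F(c_B))$. An element of this subgroup acts trivially on $\Omega$ exactly when it fixes all the fields $\mathcal K_z$. So $\bN_r=\ind^{-1}(\Lambda)$, by Subsection \ref{ss:kummer}. Clearly $\bN_r$ acts trivially on $\Omega_{r-1}$.

Embed $\bar k$, over $\F(c_B)$, in the field of iterated Puiseux series in the variables $c_B$ with coefficients in $\F$. The group $\Gal(\F/k_I)$ acts on the coefficients, and this gives
$$\Gal(\bar k/k)=\Gal(\bar k/\F(c_B))\rtimes\Gal(\F/k_I).$$
For $\omega$ over $\eta$, the field $\omega(M)$ is algebraic over $F_\eta(c_B)$. The series with coefficients in $F_\eta$ form an algebraically closed field, which therefore contains $\omega(M)$. So an element of $\Gal(\F/k_I)$ that acts trivially on $\Omega_{r-1}$ also acts trivially on $\Omega$. The image of $\Gal(\F/k_I)$ in $\bG$ thus maps isomorphically onto $\bG_{r-1}$, and is a complement to $\bN_r$. \hfill$\square$

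\subsection{The finite forms.}

\begin{proof}[Proof of Corollary \ref{c:reduced}]
The group $G$ preserves the equivalence relations. Conversely, let $\sigma$ preserve them. The assumption gives $K=K_{[n]}$, and it is inherited by the subsystem $I=I_{r-1}$ on $K_I$. By induction, as in step I above, we may assume that $\sigma$ fixes the roots $\xi$ of this subsystem. The extension $K/K_I$ is regular. So the roots over $\xi$ are the pairs $(\xi,z)$, where $z$ runs over the roots on a single variety $Y_j$. We have $\sigma(\xi,z)=(\xi,z')$, where $z'$ depends only on $z$. Thus $\sigma$ is given by an element of $\prod_j\sym_{d_r}$, and it lies in $G$ by Theorem \ref{th:irr} for trivial coverings.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:finite}]
1) Expand the coordinates of the roots on $X$ in Puiseux series, as in Subsection \ref{ss:split}. These series have finitely many conjugates, so their coefficients generate a finite extension of $k_I$. This extension lies in the compositum of $k_I$ and the fields $F_\eta$. Hence it lies in the splitting field of the subsystem $I$ on some finite extension $K'\subset M_{r-1}$ of $K_I$. By induction, we can enlarge $K'$ so that the Galois group $G'$ of this subsystem has the required form. The complement $\bG_{r-1}$ acts on the roots of the system on $KK'$ through $G'$. So the Galois group for $KK'$ is the semidirect product of the image of $\bN_r$ and $G'$. The image of $\bN_r$ is the Galois group of these roots over $\F(c_B)$, which is given by Theorem \ref{th:irr}.

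2) The group $N_i$ is the image of the normal subgroup $\Gal\big(\bar k/\bar k_{[n]\setminus i}(c_i)\big)$. The fixed field of $N_1\cdots N_n$ is a finite extension of $k$ contained in every $\bar k_{[n]\setminus i}(c_i)$. So the equation of its branch divisor in $C$ does not involve $c_i$, for any $i$, and this divisor is empty. The complement of a subvariety of codimension at least $2$ in $C$ is simply connected. Hence the fixed field is $k$, and $G=N_1\cdots N_n$. Finally, Theorem \ref{th:irr} applies to $N_i$, because every irreducible curve in $\PP_i$ is indecomposable, and the components contracted by $\ell_i$ carry no roots.
\end{proof}

\end{document}
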